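\documentclass[11pt]{article}

\usepackage{amsmath, amsthm, amssymb, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{con}{Construction}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\g}{\mathcal{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\ov}{\mathsf{ov}}
\newcommand{\loss}{\mathsf{loss}}
\newcommand{\wt}{\widetilde}

\title{Lossless monotone expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

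\begin{abstract}
We construct explicit lossless monotone expanders: $d$ increasing maps that expand every small set by a factor of $(1-\eps)d$. On $n$ points this holds for sets of size up to order $\eps^2 n/d$, which is optimal. It follows that there are explicit lossless dimension expanders over every field. The proof combines Hecke operators with a multi-scale random construction of constant size.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

An expander is \emph{lossless} if every small set of vertices has nearly as many neighbors as outgoing edges (see the survey \cite{HLW}). It is \emph{monotone} if its edges are given by a constant number of increasing maps (see \cite{DW}). We show that an expander can have both properties.

For a family of maps $\Psi$, write $\Psi(A) = \bigcup_{\psi \in \Psi} \psi(A)$. Bourgain and Yehudayoff \cite{BY}, following \cite{B}, constructed a finite family $\Psi$ of smooth increasing maps on $[0,1]$ so that $|\Psi(A)| \geq (1+c_0)|A|$ whenever $|A| \leq 1/2$. Here $c_0$ is a small constant, and $|\Psi|$ is a large one. In the following theorem, the expansion is almost equal to the number of maps.

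\setcounter{theorem}{-1}
\begin{theorem}
\label{thm: cont}
There are universal constants $C,c>0$ with the following property. Let $0<\eps \leq 1/2$ and let $d \geq C \eps^{-3} \log^{13}(1/\eps)$. Then there is an explicit family $\Psi$ of $d$ smooth increasing maps from $[0,1]$ to itself so that
$$|\Psi(A)| \geq (1-\eps) d |A|$$
for all measurable $A \subset [0,1]$ with $|A| \leq c \eps^2/d$.
\end{theorem}

By explicit we mean that $\Psi$ has a finite description, computable from $\eps$ and $d$, from which $\psi(x)$ can be found to $b$ bits in time polynomial in $b$. The maps satisfy $\psi' \geq 1-\eps$ and $\norm{\psi - \mathsf{id}}_\infty \leq \eps$. Unlike in \cite{BY}, their derivatives are large on some short intervals. If expansion of all sets of measure at most $1/2$ is also wanted, the family of \cite{BY} can be added to $\Psi$, at the price of doubling $\eps$.

The same parameters are achieved by finite graphs. Write $[n] = \{0,\ldots,n-1\}$. Throughout, increasing means strictly increasing.

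\begin{theorem}
\label{thm: disc}
Let $\eps,d$ be as in Theorem~\ref{thm: cont}. For every $n \geq n_0(\eps,d)$ there is a family $\Psi$ of $d$ increasing partial maps from $[n]$ to $[n]$, computable in time polynomial in $\log n$, so that
$$|\Psi(A)| \geq (1-\eps) d |A|$$
for all $A \subset [n]$ with $|A| \leq c \eps^2 n/d$.
\end{theorem}

The range $\eps^2 n/d$ is optimal up to the constant (Proposition~\ref{prop: limit}). Random graphs reach $\eps n/d$, so monotonicity costs exactly one factor of $\eps$. We do not determine the least possible $d$. Our bound has the same exponent $3$ as the first explicit (non-monotone) lossless expanders, due to Capalbo, Reingold, Vadhan and Wigderson \cite{CRVW}. Golowich \cite{G} achieves exponent $2$, and random graphs achieve exponent $1$. Whether monotone graphs can match these remains open.

To our knowledge, lossless monotone expanders of constant degree were not previously known to exist. Composing the maps of \cite{BY} gives $d$ maps with expansion $d^{\gamma}$, for some small $\gamma>0$. Jeronimo, Mittal, Roy and Wigderson \cite{JMRW} amplified \cite{BY} to graphs that are almost Ramanujan in terms of the vertex degree, but the number of monotone maps they use is polynomial in that degree. In the opposite direction, Dujmovi\'c, Sidiropoulos and Wood \cite{DSW} showed that three maps suffice for some expansion. Without monotonicity, there are even explicit graphs that are lossless from both sides \cite{HLMRZ}. This is impossible for monotone graphs (Section~\ref{sec: limits}).

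The reduction of Dvir and Shpilka \cite{DS} turns Theorem~\ref{thm: disc} into lossless \emph{dimension expanders}.

\begin{corollary}
For $\eps,d,n$ as in Theorem~\ref{thm: disc}, there are explicit $n \times n$ zero-one matrices $M_1,\ldots,M_d$ so that for every field $\F$ and every subspace $V \subset \F^n$ with $\dim V \leq c\eps^2 n/d$,
$$\dim (M_1 V + \cdots + M_d V) \geq (1-\eps) d \dim V .$$
\end{corollary}

Indeed, let $M_j e_x = e_{\psi_j(x)}$, or $0$ if $\psi_j(x)$ is undefined. Call the last non-zero coordinate of a vector its leading index. The set $A$ of leading indices of $V$ has size $\dim V$, and by monotonicity every element of $\Psi(A)$ is a leading index of $\sum_j M_j V$. Guruswami, Resch and Xing \cite{GRX} constructed lossless dimension expanders, with the larger range $(1-\eps)n/d$, over finite fields of size at least order $n$. Over a fixed finite field, we know of no earlier explicit construction whose expansion is even proportional to $d$.

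The proof has three parts.

\emph{Mixing maps.} We need maps of the circle that mix well and are nearly isometric. As in \cite{BY}, they come from the M\"obius action. In place of a product theorem we use the spectral gap of Hecke operators, in the spirit of the work of Lubotzky, Phillips and Sarnak on the sphere \cite{LPS}. This gives a short proof with polynomial bounds. (For spectral gaps of more general dense subgroups, see \cite{BISG}.)

\emph{A gadget.} The main step is to find a lossless monotone expander on $D$ points whose degree is only polylogarithmic in $D$. It is random: blocks of every dyadic length are shifted independently. A union bound over all sets fails, since a set can have much more entropy than the shifts that act on it. We therefore fix the shifts one scale at a time, and argue as follows.

\emph{(i) Rounding.} By a correlation inequality, the worst sets at a given scale are essentially unions of intervals of comparable length.

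\emph{(ii) Counting.} There are few such unions, so a union bound over them succeeds.

\emph{Combining the two.} A real number has an integer part and a fractional part. We first apply a mixing map, chosen according to the integer part, so that a small set is spread over many fractional parts. We then apply the gadget to the integer part. This scheme is the zig-zag product of \cite{CRVW}, and its analysis through heavy and light fibers follows \cite{G,CRT}. That products of this kind can preserve monotonicity was observed by Dvir and Wigderson \cite{DW}.

\section{A lossless monotone expander}

\begin{notation}
We write $a \lesssim b$ or $a = O(b)$ if $a \leq Cb$ for a universal constant $C$, and $a \sim b$ if $a \lesssim b \lesssim a$. Logarithms are in base two. A map is \emph{piecewise M\"obius} if every bounded part of its domain splits into finitely many intervals $[x,x')$ with rational endpoints, on each of which the map is a bounded M\"obius map with rational coefficients. Jumps are allowed, and derivatives are taken inside the pieces.
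\end{notation}

The \emph{overlap} of finitely many sets $E_j$ is
$$\ov\big((E_j)_j\big) = \sum_j |E_j| - \Big| \bigcup_j E_j \Big| = \int \Big( \sum_j {\bf 1}_{E_j} - 1 \Big)_+ ,$$
with respect to Lebesgue measure or counting measure. It can only grow when the sets grow.

We keep two parameters apart: $\eta$ bounds the distortion of the maps, and $\eps$ bounds the overlap of their images. From here through Section~\ref{sec: smooth}, both are powers of two and at most $1/32$. The first ingredient is proved in Section~\ref{sec: hecke}.

\begin{lemma}
\label{lem: mix}
There is a universal constant $C_0$ so that for every $0<\lambda<1/2$ there is an explicit non-empty multiset $\g$ of increasing piecewise M\"obius homeomorphisms of $\R$ with the following properties.
\begin{enumerate}
\item $|\g| \leq (\eta \lambda)^{-C_0}$.
\item Every $g \in \g$ satisfies $g(x+1) = g(x)+1$, $0 \leq g(0) < 1$ and $|g'-1| \leq \eta$.
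\item For all measurable $V,H \subset [0,1)$,
$$\frac{1}{|\g|} \sum_{g \in \g} \big| \{ v \in V : g(v) \in H + \Z \} \big| \leq C_0 |V||H| + \lambda \sqrt{|V||H|} .$$
\end{enumerate}
\end{lemma}

The second ingredient is the gadget. It consists of maps $\varphi_{a,b}$ on $[D]$, arranged in $k$ layers $a \in [k]$ of $m$ maps $b \in [m]$ each. Different layers may act on different sets. For $T \subset [k] \times [D]$, let $T^a = \{x : (a,x) \in T\}$ and
$$\loss(T) = \ov\big( (\varphi_{a,b}(T^a))_{a,b} \big) \leq m |T| .$$
The next lemma is proved in Section~\ref{sec: gadget}.

\begin{lemma}
\label{lem: gadget}
Let $k,m$ be positive integers and let $D,L$ be powers of two so that
$$D \geq 2m/\eta, \qquad L \geq \log(16kD), \qquad m \geq 64 L^6/(\eps \eta).$$
Then there are increasing maps $\varphi_{a,b} : [D] \to [(1+3\eta)D]$ so that
$$\loss(T) \leq 12 e^8 \eps m |T|$$
for all $T \subset [k] \times [D]$ of size at most $\tau = \eps \eta D/m$.
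\end{lemma}

\begin{con}
Let $C_1$ be a large universal constant, and let $d \geq 2$ satisfy
\begin{equation}
\label{eqn: d large}
d \geq C_1 \eps^{-2} \eta^{-1} \log^{13} d .
\end{equation}
Set
$$t = \lceil 2 \log d \rceil, \qquad k = t/\eps, \qquad m = \lfloor d/k \rfloor, \qquad \lambda = d^{-2}.$$
Let $\g$ be given by Lemma~\ref{lem: mix}, and let $q$ be the least power of two with $q \geq \max\{|\g|,d\}$. Set
$$M = 1/\eta - 1, \qquad N = M q^t, \qquad D = (M+1) q^t .$$

Fix a map $\pi : \F_q \to \g$ whose fibers have size at most $2q/|\g|$, and fix distinct $z_a \in \F_q$ for $a \in [k]$. List the polynomials of degree less than $t$ over $\F_q$ as $P_i$, $i \in [q^t]$, and put $g_{i,a} = \pi(P_i(z_a))$. Define $\alpha_a : [0,N) \to [0,D)$ by
$$\alpha_a(x) = g_{i,a}(x) + i \qquad \text{for } x \in [iM,(i+1)M).$$

Find maps $\varphi_{a,b}$ as in Lemma~\ref{lem: gadget} by exhaustive search. Extend them to $[0,D)$ by $\varphi_{a,b}(x+w) = \varphi_{a,b}(x)+w$ for $x \in [D]$ and $w \in [0,1)$. Finally, define $\psi_{a,b} : [0,1) \to [0,1)$ by
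$$\psi_{a,b}(x) = \frac{\varphi_{a,b}(\alpha_a(Nx))}{(1+3\eta)D}.$$
Let $\psi_1,\ldots,\psi_d$ be these $km$ maps, followed by $d-km$ copies of $\psi_{0,0}$.
\end{con}

Lemma~\ref{lem: gadget} does apply. Since $q \leq d^{O(1)}$, we can take $L \lesssim \log^2 d$, while \eqref{eqn: d large} gives $m \gtrsim C_1 \log^{12} d/(\eps \eta)$. Also $D \geq d^2/\eta \geq 2m/\eta$.

The map $\alpha_a$ sends $[iM,(i+1)M)$ into $[i(M+1),(i+1)(M+1))$, so it is increasing. Hence every $\psi_j$ is increasing and piecewise M\"obius. As $N = (1-\eta)D$,
$$1-5\eta \leq \psi_j' \leq 1 .$$

\begin{thm}
\label{thm: core}
There is a universal constant $c_1>0$ so that for all measurable $A \subset [0,1)$ with $|A| \leq c_1 \eps \eta/d$,
$$\ov\big( (\psi_j(A))_j \big) \lesssim \eps d |A| .$$
\end{thm}

Theorems~\ref{thm: cont} and~\ref{thm: disc} follow from the case $\eta = \eps$ (Section~\ref{sec: smooth}). Theorem~\ref{thm: core}, in turn, follows from the next proposition, which is proved in Section~\ref{sec: spread}. For $A \subset [0,N)$ and $w \in [0,1)$, define the \emph{fiber}
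$$T_w = \{ (a,x) \in [k] \times [D] : x + w \in \alpha_a(A) \},$$
and let $H = \{ w : |T_w| > \tau\}$ be the set of \emph{heavy} fibers.

\begin{prop}
\label{prop: spread}
If $A \subset [0,N)$ is measurable and $|A| \leq \eps \eta D/(48 C_0 d)$, then
$$\int_H |T_w| \, dw \leq 12 \eps k |A| .$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm: core}]
Take $c_1 = 1/(48C_0)$, and consider the fibers of the dilated set $NA$. The maps $\varphi_{a,b}$ preserve fractional parts, so
$$\ov\big( (\psi_{a,b}(A))_{a,b} \big) = \frac{1}{(1+3\eta)D} \int_0^1 \loss(T_w) \, dw .$$
Use Lemma~\ref{lem: gadget} for $w \notin H$, and the trivial bound for $w \in H$. Since $\int_0^1 |T_w| dw = \sum_a |\alpha_a(NA)| \leq 2kN|A|$, Proposition~\ref{prop: spread} gives
$$\int_0^1 \loss(T_w) \, dw \lesssim \eps m \int_0^1 |T_w| \, dw + m \int_H |T_w| \, dw \lesssim \eps m k N |A| \leq \eps d D |A| .$$
There are fewer than $k \leq \eps d$ repeated maps, and each adds at most $|A|$ to the overlap.
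\end{proof}

\section{Finding mixing maps}
\label{sec: hecke}

Let $\Gamma = \SL_2(\Z)$, and normalize Haar measure so that $X = \Gamma \backslash \SL_2(\R)$ has measure one. For a prime $p$, let $G_p \subset \SL_2(\R)$ be the set of integer matrices of determinant $p$, divided by $\sqrt{p}$. It is a union of $p+1$ cosets $\Gamma \gamma$. The Hecke operator on $L^2(X)$ is
$$\T_p F(g) = \frac{1}{p+1} \sum_{\gamma \in \Gamma \backslash G_p} F(\gamma g).$$
We use the following standard bound (see \cite{COU,GM}). It follows from the spectral decomposition of $L^2(X)$ and the estimate $p^{1/4}+p^{-1/4}$ for normalized Hecke eigenvalues of cusp forms (Deligne, Gelbart--Jacquet).

\begin{thm}
\label{thm: hecke}
For all $F \in L^2(X)$, we have $\norm{\T_p F - \int_X F}_2 \lesssim p^{-1/4} \norm{F}_2$.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem: mix}]
Let $\Omega_\rho$ be the set of $g \in \SL_2(\R)$ with operator norm at most $e^\rho$. It is invariant under inversion and under multiplication by rotations, and $\Omega_\rho \Omega_{\rho'} \subset \Omega_{\rho + \rho'}$. It is the preimage of a hyperbolic disc of radius $2\rho$, so $|\Omega_\rho| \sim \rho^2$ for $\rho \leq 1$.

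Let $f_1,f_2$ be bounded real functions supported in $\Omega_1$, and let $F_i(g) = \sum_{\gamma \in \Gamma} f_i(\gamma g)$. Since $\Gamma \cap \Omega_2$ is finite, $\norm{F_i}_2 \lesssim \norm{f_i}_2$. Unfolding $\langle F_1, \T_p F_2 \rangle$ and applying Theorem~\ref{thm: hecke},
\begin{equation}
\label{eqn: unfold}
\frac{1}{p+1} \sum_{\gamma \in G_p} \int f_1(g) f_2(\gamma g) \, dg = \int f_1 \int f_2 + O\big( p^{-1/4} \norm{f_1}_2 \norm{f_2}_2 \big).
\end{equation}
Set $\rho = \eta/10$. Let $p$ be the least prime above $(C \rho^{-2} \lambda^{-1})^4$, with $C$ a large universal constant, and let
$$\g_0 = G_p \cap \Omega_\rho .$$
The entries are bounded, so $|\g_0| \lesssim p^2$. For a lower bound, use \eqref{eqn: unfold} with $f_1 = f_2 = {\bf 1}_{\Omega_{\rho/2}}$. Only $\gamma \in \g_0$ contribute, each at most $|\Omega_{\rho/2}|$. Hence
\begin{equation}
\label{eqn: many}
\frac{|\g_0|}{p+1} \geq |\Omega_{\rho/2}| - O(p^{-1/4}) \gtrsim \rho^2 .
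\end{equation}

Give the real projective line $\PP$ its rotation-invariant probability measure, and fix $o \in \PP$. If $g$ is uniform in $\Omega_\rho$ or in $\Omega_{2\rho}$, then $go$ is uniform in $\PP$. For $V,H \subset \PP$, take
$$f_1(g) = {\bf 1}_{\Omega_\rho}(g) {\bf 1}_V(go), \qquad f_2(g) = {\bf 1}_{\Omega_{2\rho}}(g) {\bf 1}_H(go).$$
All terms on the left of \eqref{eqn: unfold} are non-negative, and for $\gamma \in \g_0$ the integral equals $|\Omega_\rho| \, |V \cap \gamma^{-1} H|$. Together with \eqref{eqn: many},
\begin{equation}
\label{eqn: mix P}
\frac{1}{|\g_0|} \sum_{\gamma \in \g_0} |V \cap \gamma^{-1} H| \lesssim |V||H| + \rho^{-2} p^{-1/4} \sqrt{|V||H|}.
\end{equation}
Every $\gamma \in \g_0$ preserves the orientation of $\PP$, and its derivative with respect to the angle lies in $[e^{-2\rho},e^{2\rho}]$.

It remains to choose rational coordinates. The map $x \mapsto \tan(\pi x)$ identifies $\R/\Z$ with $\PP$ and preserves measure. On $[-1/4,1/4]$, let $h$ be a piecewise linear approximation to it, with rational vertices and $h(\pm 1/4) = \pm 1$. On $[1/4,3/4]$, let $h(x) = -1/h(x-1/2)$. For a fine enough approximation, $h : \R/\Z \to \PP$ is a homeomorphism whose derivative with respect to the two measures lies in $[e^{-\rho},e^{\rho}]$.

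Let $\g$ consist of the lifts to $\R$ of the maps $h^{-1} \gamma h$, $\gamma \in \g_0$, normalized by $0 \leq g(0) < 1$. These maps are piecewise M\"obius, because $\gamma$ acts as an integer matrix. Their derivatives lie in $[e^{-4\rho},e^{4\rho}] \subset [1-\eta,1+\eta]$. The map $h$ changes measures by a bounded factor, so the third property follows from \eqref{eqn: mix P} and the choice of $p$.
\end{proof}

\section{Spreading via sampling}
\label{sec: spread}

The idea is that few points are sent to heavy fibers by many of the maps $\alpha_a$.

\begin{proof}[Proof of Proposition~\ref{prop: spread}]
Let $\mu = \int_H |T_w| dw$ and $\beta = |H|$, so that $\tau \beta \leq \mu$. Let $u(x)$ be the number of $a \in [k]$ with $\alpha_a(x) \in H + \Z$. Since $\alpha_a' \leq 2$,
\begin{equation}
\label{eqn: mu}
\mu = \sum_a |\alpha_a(A) \cap (H+\Z)| \leq 2 \int_A u(x) \, dx .
\end{equation}

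Let $i$ be uniform in $[q^t]$. The maps $g_{i,a}$, $a \in [k]$, are $t$-wise independent and identically distributed, and each takes any given value with probability at most $2/|\g|$. For $v \in [0,1)$, let
$$p(v) = \Pr_i [ g_{i,a}(v) \in H + \Z ].$$
The derivative bound gives $\int_0^1 p \leq 2 \beta$. Set $\theta = 2C_0 \beta + \eps$ and $V = \{v : p(v) > \theta\}$. By Lemma~\ref{lem: mix},
$$\theta |V| \leq \int_V p \leq 2C_0 |V| \beta + 2 \lambda \sqrt{|V| \beta},$$
and so $|V| \leq 4 \lambda^2 \beta/\eps^2$.

Now fix $v \notin V$ and $l \in [M]$. The number $u = u(iM+l+v)$ is a sum of $k$ indicators that are $t$-wise independent and have mean $p(v)$. Thus $\E \binom{u}{t} \leq (kp(v))^t/t!$. If $u \geq 3\theta k$, then $\binom{u}{t} \geq (2\theta k)^t/t!$, because $t = \eps k \leq \theta k$. By Markov's inequality,
$$\Pr_i [ u \geq 3 \theta k ] \leq \Big( \frac{p(v)}{2\theta} \Big)^t \leq \frac{2^{-t} p(v)}{\eps}.$$
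So the set $E = \{x \in [0,N) : u(x) \geq 3\theta k\}$ satisfies
$$|E| \leq N \beta \Big( \frac{4\lambda^2}{\eps^2} + \frac{2^{1-t}}{\eps} \Big) \leq N \beta \frac{\eps \eta}{8d} \leq \frac{\tau \beta}{8k},$$
where we used $2^{-t} \leq \lambda = d^{-2}$ and \eqref{eqn: d large}. The assumption on $A$ gives $12 C_0 k |A| \leq \tau/4$. Hence, by \eqref{eqn: mu},
$$\mu \leq 6 \theta k |A| + 2k|E| \leq 6 \eps k |A| + \frac{\tau \beta}{4} + \frac{\tau \beta}{4} \leq 6 \eps k |A| + \frac{\mu}{2}. \qedhere$$
\end{proof}

\section{A monotone gadget}
\label{sec: gadget}

This section proves Lemma~\ref{lem: gadget}. We define random maps whose expected loss is small. We then fix the random choices from the coarsest level to the finest, so that the conditional expected loss of every set stays small. There are at most $L$ levels, and each costs a factor of $1+O(1/L)$.

\subsection{Random maps}

Define $S$ by $2^S \leq \eta D/m < 2^{S+1}$, so that $1 \leq S \leq L$. For every \emph{level} $s \in \{1,\ldots,S\}$, divide $[D]$ into \emph{blocks} of length
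$$B_s = 2L^2 2^s/\eta .$$
The point $x$ lies in block number $I_s(x) = \lfloor x/B_s \rfloor$. For every $j = (a,b)$, every level $s$ and every block $I$, choose an independent integer \emph{offset} $X_{j,s,I}$ with
$$\Pr[X_{j,s,I} = z] = Z_s^{-1} e^{-|z|/2^s} \qquad \text{for } |z| \leq L 2^s .$$
The normalizing constant satisfies $Z_s \geq 2^{s}/2$. Consequently
\begin{equation}
\label{eqn: tail}
\Pr\big[ |X_{j,s,I}| > (L-1)2^s \big] \leq 4 e^{1-L} \leq 1/m .
\end{equation}
Define
$$\varphi_j(x) = x + b 2^S + \sum_{s=1}^S \Big( L 2^s (2 I_s(x)+1) + X_{j,s,I_s(x)} \Big).$$
On block $I$, the $s$-th summand is a constant in $[2L2^s I, \, 2L2^s(I+1)]$. So every summand is non-negative and non-decreasing in $x$, and $\varphi_j$ is increasing. Since $2L2^s I_s(x) \leq \eta D/L$ and $4L \leq m$,
$$\varphi_j(x) \leq x + m2^S + \eta D + 4L2^S \leq x + 3\eta D .$$

For $0 \leq s \leq S$, write $\Pr_s$ for probability conditioned on the offsets of all levels above $s$, and let $\Phi_s(T)$ be the corresponding conditional expectation of $\loss(T)$. Thus $\Phi_S(T) = \E\, \loss(T)$ and $\Phi_0(T) = \loss(T)$. We compare $\Phi_s$ with
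$$U(T) = \eps m |T| \Big( 1 + \frac{|T|}{\sigma} \Big), \qquad \text{where } \sigma = \eps 2^S > \tau/2 .$$

Different maps are independent, also under $\Pr_s$. Therefore
$$\Phi_s(T) = \sum_y \Lambda(p(y)), \qquad p_j(y) = {\Pr}_s [ y \in \varphi_j(T^a) ] = \sum_{x \in T^a} {\Pr}_s[\varphi_j(x) = y],$$
where, for a vector $p = (p_j)$ with entries in $[0,1]$,
$$\Lambda(p) = \sum_j p_j - 1 + \prod_j (1-p_j).$$
The function $\Lambda$ is non-decreasing and $1$-Lipschitz in each coordinate. It equals $\E(Y-1)_+$, where $Y$ counts the successes in independent trials with probabilities $p_j$. We shall use
\begin{equation}
\label{eqn: Lambda}
\Lambda(p) \leq \frac12 \Big( \sum_j p_j \Big)^2 \qquad \text{and} \qquad \Lambda(p) \leq \kappa^2 \Lambda(p/\kappa) \ \text{ for } \kappa \geq 1 .
\end{equation}
The first holds as $(Y-1)_+ \leq \binom{Y}{2}$. For the second, keep each success independently with probability $1/\kappa$. Each of the $(Y-1)_+$ successes after the first one is kept together with the first with probability $\kappa^{-2}$.

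\begin{claim}
\label{clm: top}
$\Phi_S(T) \leq 4 U(T)$ for all $T$.
\end{claim}

\begin{proof}
Fix $a$ and $x$. The law of $\varphi_{a,b}(x) - b2^S$ does not depend on $b$, and is that of a level-$S$ offset plus an independent integer. Since $\sum_{b \in \Z} e^{-|z - b2^S|/2^S} \leq 4$ for all $z$, we get $\sum_b \Pr[\varphi_{a,b}(x) = y] \leq 8/2^S$. Hence $\sum_j p_j(y) \leq 8|T|/2^S$ for all $y$. Also $\sum_{y,j} p_j(y) = m|T|$. By \eqref{eqn: Lambda}, $\Phi_S(T) \leq 4m|T|^2/2^S \leq 4U(T)$.
\end{proof}

\subsection{Rounding to cells}

For $0 \leq s \leq S$, let
$$r_s = \max\big\{ 1, \ \min\{2^s,\sigma\}/L \big\}.$$
An \emph{$s$-cell} is a subset of $[k] \times [D]$ of the form $\{a\} \times \{ir_s,\ldots,(i+1)r_s-1\}$. As $r_s$, $B_s$ and $D$ are powers of two, the $s$-cells partition $[k] \times [D]$ and are aligned with the blocks of all levels.

Given $T$, let $\wt T$ be the random union of $s$-cells that contains each cell $Q$ independently with probability $|T \cap Q|/r_s$. The next claim says that $\wt T$ loses at least about as much as $T$.

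\begin{claim}
\label{clm: round}
Fix the offsets of the levels above $s$. For every $T$,
$$\Phi_s(T) \leq e^{4/L} \, \E \Phi_s(\wt T) + |T| \qquad \text{and} \qquad \E U(\wt T) \leq (1+1/L) U(T).$$
\end{claim}

\begin{proof}
If $r_s = 1$ then $\wt T = T$. So assume that $r_s = \min\{2^s,\sigma\}/L > 1$. The second inequality follows from $\E|\wt T| = |T|$ and $\E |\wt T|^2 \leq |T|^2 + r_s |T|$.

Let $j = (a,b)$, and let $(a,x),(a,x')$ be in the same cell. At every level $s'$ with $B_{s'} \geq r_s$, the points $x,x'$ share a block. At any other level, the cell consists of $r_s/B_{s'}$ blocks, so the summands of $x$ and $x'$ differ by at most $2L2^{s'} r_s/B_{s'} = \eta r_s/L$. Thus we can write
$$\varphi_j(x) = X + Y, \qquad \varphi_j(x') = X + Y', \qquad |Y - Y'| \leq 2r_s \leq 2 \cdot 2^s/L ,$$
where $X$ is their common level-$s$ offset and $Y,Y'$ depend only on other offsets. Set $\kappa = e^{2/L}$. If $|z| \leq (L-1)2^s$ and $|z-z'| \leq 2 \cdot 2^s/L$, then $\Pr[X = z] \leq \kappa \Pr[X = z']$. Hence
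$${\Pr}_s[\varphi_j(x) = y] \leq \kappa \, {\Pr}_s[\varphi_j(x') = y] + {\Pr}_s\big[ \varphi_j(x) = y, \ |X| > (L-1)2^s \big].$$
Average this over $x'$ in the cell of $x$, and sum over $x \in T^a$. With $\wt p_j(y)$ defined from $\wt T$ as $p_j(y)$ is from $T$, we obtain
$$p_j(y) \leq \kappa \, \E \wt p_j(y) + \xi_j(y),$$
where $\xi_j(y) \geq 0$ and, by \eqref{eqn: tail}, $\sum_{j,y} \xi_j(y) \leq |T|$.

Let $p'_j(y) = \min\{ p_j(y), \kappa \E \wt p_j(y) \}$. By the properties of $\Lambda$,
$$\Lambda(p(y)) - \sum_j \xi_j(y) \leq \Lambda(p'(y)) \leq \kappa^2 \Lambda(p'(y)/\kappa) \leq \kappa^2 \Lambda(\E \wt p(y)).$$
Harris' inequality \cite{H} states that non-negative, non-increasing functions $f_j$ of independent bits satisfy $\E \prod_j f_j \geq \prod_j \E f_j$. Applied to $f_j = 1 - \wt p_j(y)$, it gives $\Lambda(\E \wt p(y)) \leq \E \Lambda(\wt p(y))$. Now sum over $y$.
\end{proof}

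\subsection{Fixing one level}

We need a tail bound for self-bounding functions, due to McDiarmid and Reed \cite{MR} (see also \cite{BLM}).

\begin{thm}
\label{thm: self}
Let $f \geq 0$ be a function of finitely many independent discrete random variables. Assume that there are functions $f_i$, with $f_i$ not depending on the $i$-th variable, so that $0 \leq f - f_i \leq 1$ and $\sum_i (f-f_i) \leq 2f$. Then for all $z>0$,
$$\Pr[ f \geq \E f + z ] \leq \exp\Big( - \frac{z^2}{4(\E f + z)} \Big).$$
\end{thm}

\begin{claim}
\label{clm: level}
Let $1 \leq s \leq S$, and fix the offsets of the levels above $s$. The offsets of level $s$ can be chosen so that every union $T$ of $(s-1)$-cells satisfies
$$\Phi_{s-1}(T) \leq (1+1/L) \Phi_s(T) + U(T)/L .$$
\end{claim}

\begin{proof}
Let $T$ be a union of $\ell \geq 1$ cells, and let $B = \min\{B_s,|T|\}$. Consider $f = \Phi_{s-1}(T)/B$ as a function of the offsets of level $s$. Its mean is $\Phi_s(T)/B$.

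For $j = (a,b)$ and a level-$s$ block $I$, define $f_{j,I}$ in the same way as $f$, but with the set $\varphi_j(T^a)$ replaced by $\varphi_j(T^a \setminus I)$. It does not depend on $X_{j,s,I}$. The replacement decreases the overlap by the number of points of $\varphi_j(T^a \cap I)$ that are also covered by another map, which is between $0$ and $B$. A point covered $Y \geq 2$ times is counted in $Y \leq 2(Y-1)$ of these decreases, so their sum is at most $2\,\loss(T)$. Averaging over the levels below $s$, we see that Theorem~\ref{thm: self} applies.

Take $z = \E f/L + 16L^2 \ell$. Then $\E f + z \leq 2Lz$, so the probability that $f \geq \E f + z$ is at most $e^{-z/(8L)} \leq e^{-2L\ell}$. There are at most $(kD)^\ell \leq e^{L\ell}$ unions of $\ell$ cells, and $\sum_{\ell \geq 1} e^{-L\ell} < 1$. So, for some choice of the offsets, all these unions satisfy
$$\Phi_{s-1}(T) \leq (1+1/L) \Phi_s(T) + 16 L^2 |T| \frac{B}{r_{s-1}} .$$
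If $2^{s-1} \leq \sigma$, then $B/r_{s-1} \leq L B_s/2^{s-1} = 4L^3/\eta$. Otherwise, $B/r_{s-1} \leq L|T|/\sigma$. In both cases the last term is at most
$$\frac{64 L^5}{\eta} |T| \Big( 1 + \frac{|T|}{\sigma} \Big) \leq \frac{U(T)}{L},$$
by the assumption on $m$.
\end{proof}

\subsection{Proof of the gadget lemma}

\begin{proof}[Proof of Lemma~\ref{lem: gadget}]
Let $K_s = 4e^{8(S-s)/L}$. We fix the levels $S,S-1,\ldots,1$ in turn, maintaining
$$\Phi_s(T) \leq K_s U(T) \qquad \text{for all } T \subset [k] \times [D].$$
For $s = S$ this is Claim~\ref{clm: top}. Assume it holds for some $s \geq 1$, and fix level $s$ by Claim~\ref{clm: level}. Every union $T$ of $(s-1)$-cells then satisfies $\Phi_{s-1}(T) \leq e^{2/L} K_s U(T)$. For general $T$, Claim~\ref{clm: round} and the bound $|T| \leq U(T)/L$ give
$$\Phi_{s-1}(T) \leq e^{7/L} K_s U(T) + U(T)/L \leq K_{s-1} U(T).$$
At the end, $\loss(T) \leq 4e^8 U(T)$ for all $T$. If $|T| \leq \tau < 2\sigma$, then $U(T) \leq 3 \eps m |T|$.
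\end{proof}

\section{Smoothing and discretizing}
\label{sec: smooth}

Take the maps $\psi_1,\ldots,\psi_d$ of Theorem~\ref{thm: core} with $\eta = \eps$. We prove Theorems~\ref{thm: cont} and~\ref{thm: disc} with $1-O(\eps)$ in place of $1-\eps$. This suffices: one may replace $\eps$ by a power of two that is smaller by a constant factor, and \eqref{eqn: d large} then follows from $d \geq C\eps^{-3} \log^{13}(1/\eps)$ for $C$ large.

Fix rationals $0 = x_0 < \cdots < x_u = 1$ so that all the maps are M\"obius on every piece $[x_i,x_{i+1})$.

\begin{proof}[Proof of Theorem~\ref{thm: cont}]
Smoothing all the maps at the same place could ruin the expansion of tiny sets there. So we let the maps take turns.

Choose a rational $0 < \zeta \leq \eps/u$ that is less than half the length of every piece. For $i \in [u]$, let $J_i = [x_i,x_{i+1}] - i\zeta$. These intervals cover $J = [0,1-(u-1)\zeta]$. Consecutive ones meet in an interval of length $\zeta$, and there are no other intersections. On $J_i$, let $\theta_{j,i}(z) = \psi_j(z+i\zeta)$, extended to the right endpoint by continuity. As $\psi_j$ is increasing, $\theta_{j,i} \leq \theta_{j,i+1}$ on $J_i \cap J_{i+1}$.

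Divide each intersection $J_i \cap J_{i+1}$ into $d$ equal parts. Let $\chi$ be a smooth non-decreasing function that rises from $0$ to $1$ in the interior of the $j$-th part. On the intersection, define
$$\theta_j = (1-\chi) \theta_{j,i} + \chi \theta_{j,i+1},$$
and on the rest of $J_i$ let $\theta_j = \theta_{j,i}$. Then $\theta_j : J \to [0,1]$ is smooth and $\theta_j' \geq 1-5\eps$.

Let $A \subset J$ with $|A| \leq c_1\eps^2/(2d)$. The set $A^* = \bigcup_i ((A \cap J_i) + i\zeta)$ has measure at most $2|A|$. Let $A_j$ be $A$ without the $j$-th parts of the intersections. Then $\sum_j |A_j| \geq (d-1)|A|$, and $\theta_j(A_j) \subset \psi_j(A^*)$ up to finitely many points. By Theorem~\ref{thm: core},
$$\Big| \bigcup_j \theta_j(A) \Big| \geq \sum_j |\theta_j(A_j)| - \ov\big( (\psi_j(A^*))_j \big) \geq (1-O(\eps)) d|A| .$$
Finally, compose each $\theta_j$ with the linear map from $[0,1]$ onto $J$, whose slope is at least $1-\eps$.
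\end{proof}

If any fixed finite order of smoothness is enough, $\chi$ can be a rational spline. The maps then send rationals to rationals and can be evaluated exactly, as in \cite{BY}.

\begin{proof}[Proof of Theorem~\ref{thm: disc}]
Let $n' = n + 7(u+1)$ and $P = 1/(8\eps) \geq 4$. Define $f_j(x) = (n-1)\psi_j(x/n')$ on $[0,n')$. For $n$ large, $f_j' \geq 1-1/P$, and all jumps of $f_j$ are upward.

Rounding $f_j$ need not give an injective map, so each map skips one residue class. For $x \in [n']$, let $e_j(x) \in [P]$ be the residue of $x-j$ modulo $P$. If $e_j(x) \neq 0$, define
$$\omega_j(x) = \big\lfloor f_j(x) + e_j(x)/P \big\rfloor \in [n],$$
and otherwise leave $\omega_j(x)$ undefined. Between adjacent points $x,x+1$ of the domain, the expression inside the floor grows by at least $(1-1/P)+1/P = 1$. Across a skipped point it grows by at least $2(1-1/P)-(P-2)/P = 1$. So $\omega_j$ is increasing. Every $x$ is skipped by at most $\lceil d/P \rceil \lesssim \eps d$ maps.

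Restrict the maps to the first $n$ points of $[n']$ that are at distance more than $3$ from all the points $n'x_i$, and identify these with $[n]$ in order. If $x$ is such a point and $\omega_j(x) = y$, then $|f_j(x) - y| < 1$ and $f_j$ is continuous on $[x-3,x+3]$. Hence $f_j([x-3,x+3]) \supset [y,y+1]$.

Let $A$ be a set of at most $c_1 \eps^2 n/(6d)$ of these points, and let $A^* = A + [-3,3]$. By the last inclusion and Theorem~\ref{thm: core},
$$\ov\big( (\omega_j(A))_j \big) \leq \ov\big( (f_j(A^*))_j \big) \lesssim \eps d |A^*| \leq 6 \eps d |A| .$$
Since $\sum_j |\omega_j(A)| \geq (1-O(\eps))d|A|$, the expansion follows. Evaluating $\omega_j$ takes a constant number of arithmetic operations on rationals with $O(\log n)$ bits.
\end{proof}

\section{Limits of monotone expansion}
\label{sec: limits}

The range in Theorem~\ref{thm: disc} cannot be enlarged. The reason is that maps defined on most points cannot move points far.

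\begin{prop}
\label{prop: limit}
Let $\eps>0$ be smaller than a suitable universal constant, let $d \geq 24$ and let $n \geq d/\eps^2$. Let $\Psi$ be a family of $d$ increasing partial maps from $[n]$ to $[n]$. If $|\Psi(A)| \geq (1-\eps)d|A|$ for all $A$ of size at most $u$, then $u \lesssim \eps^2 n/d$.
\end{prop}

\begin{proof}
We may assume that $u$ is a positive integer. Then every point has at least $(1-\eps)d$ distinct images. In particular, an average map is undefined on at most $\eps n$ points, and at most $d/2$ maps are undefined on more than $2\eps n$ points. Each of the other maps satisfies $\psi(x) \leq x + 2\eps n$, as it must leave room for the images of the points above $x$.

Let $w = \lceil \eps n \rceil$. Every $x \in [w]$ thus has at least $d/4$ distinct images in $[3w]$. For $y \in [3w]$, let $\Delta_y \leq d$ be the number of $x \in [w]$ that have $y$ as an image. The average of $\Delta_y$ is at least $d/12 \geq 2$, so by convexity $\sum_y \binom{\Delta_y}{2} \gtrsim d^2 w$.

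Let $v = \min\{u,\lfloor w/d \rfloor\}$, and let $A$ be a uniformly random subset of $[w]$ of size $v$. Let $Y_y$ be the number of $x \in A$ that have $y$ as an image. We have $(Y_y-1)_+ \geq \binom{Y_y}{2} - \binom{Y_y}{3}$. Since $\Delta_y v \leq w$, also $\E \binom{Y_y}{3} \leq \frac13 \E \binom{Y_y}{2}$. Therefore
$$\eps d v \geq \E \sum_y (Y_y-1)_+ \geq \frac23 \sum_y \binom{\Delta_y}{2} \frac{v(v-1)}{w^2} \gtrsim \frac{d^2 v(v-1)}{w}.$$
As $\eps w/d \geq 1$, this gives $v \lesssim \eps w/d$. For $\eps$ small it follows that $v < \lfloor w/d \rfloor$, and so $u = v \lesssim \eps^2 n/d$.
\end{proof}

Finally, the expansion in Theorem~\ref{thm: disc} is necessarily one-sided. For every $l$, an increasing partial map satisfies $\psi([l]) \subset [l]$ or $\psi^{-1}([l]) \subset [l]$. One of the two options holds for at least half of the maps. So either $\Psi$ or the family of its inverses expands the set $[l]$ by a factor of at most $d/2+1$.

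\begin{thebibliography}{HLMRZ}

\bibitem[BLM]{BLM} S. Boucheron, G. Lugosi and P. Massart. On concentration of self-bounding functions. \emph{Electron. J. Probab.} 14 (2009), 1884--1899.

\bibitem[B]{B} J. Bourgain. Expanders and dimensional expansion. \emph{C. R. Math.} 347 (2009), 357--362.

\bibitem[BY]{BY} J. Bourgain and A. Yehudayoff. Monotone expansion. arXiv:1108.2555. Journal version: Expansion in $\SL_2(\R)$ and monotone expanders, \emph{Geom. Funct. Anal.} 23 (2013), 1--41.

\bibitem[BISG]{BISG} R. Boutonnet, A. Ioana and A. Salehi Golsefidy. Local spectral gap in simple Lie groups and applications. \emph{Invent. Math.} 208 (2017).

\bibitem[CRVW]{CRVW} M. Capalbo, O. Reingold, S. Vadhan and A. Wigderson. Randomness conductors and constant-degree lossless expanders. STOC 2002.

\bibitem[COU]{COU} L. Clozel, H. Oh and E. Ullmo. Hecke operators and equidistribution of Hecke points. \emph{Invent. Math.} 144 (2001), 327--351.

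\bibitem[CRT]{CRT} I. Cohen, R. Roth and A. Ta-Shma. HDX condensers. FOCS 2023.

\bibitem[DSW]{DSW} V. Dujmovi\'c, A. Sidiropoulos and D. R. Wood. Layouts of expander graphs. arXiv:1501.05020.

\bibitem[DS]{DS} Z. Dvir and A. Shpilka. Towards dimension expanders over finite fields. \emph{Combinatorica} 31 (2011).

\bibitem[DW]{DW} Z. Dvir and A. Wigderson. Monotone expanders: constructions and applications. \emph{Theory Comput.} 6 (2010), 291--308.

\bibitem[GM]{GM} D. Goldstein and A. Mayer. On the equidistribution of Hecke points. \emph{Forum Math.} 15 (2003), 165--189.

\bibitem[G]{G} L. Golowich. New explicit constant-degree lossless expanders. arXiv:2306.07551.

\bibitem[GRX]{GRX} V. Guruswami, N. Resch and C. Xing. Lossless dimension expanders via linearized polynomials and subspace designs. \emph{Combinatorica} 41 (2021).

\bibitem[H]{H} T. E. Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.} 56 (1960), 13--20.

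\bibitem[HLW]{HLW} S. Hoory, N. Linial and A. Wigderson. Expander graphs and their applications. \emph{Bull. Amer. Math. Soc.} 43 (2006), 439--561.

\bibitem[HLMRZ]{HLMRZ} J.-T. Hsieh, A. Lubotzky, S. Mohanty, A. Reiner and R. Y. Zhang. Explicit lossless vertex expanders. arXiv:2504.15087.

\bibitem[JMRW]{JMRW} F. G. Jeronimo, T. Mittal, S. Roy and A. Wigderson. Almost Ramanujan expanders from arbitrary expanders via operator amplification. arXiv:2209.07024.

\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips and P. Sarnak. Hecke operators and distributing points on the sphere I. \emph{Comm. Pure Appl. Math.} 39 (1986), S149--S186.

\bibitem[MR]{MR} C. McDiarmid and B. Reed. Concentration for self-bounding functions and an inequality of Talagrand. \emph{Random Structures Algorithms} 29 (2006), 549--557.

\end{thebibliography}

\end{document}
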